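\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{On a local-global principle for divisibility in the top cohomology of finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

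\begin{abstract}
Let $K$ be a finitely generated field of Kronecker dimension $d\geq 2$ and let $n$ be any positive integer. We prove that an element of $H^{d+1}(K,\Z/n(d))$ is divisible by a given element of $H^d(K,\Z/n(d-1))$ as soon as this holds over the completions of $K$ at its divisorial valuations.
\end{abstract}

\section{Introduction}

Let $K$ be a finitely generated field of Kronecker dimension $d$. Thus $K$ is the function field of
\begin{itemize}
\item[(i)] a variety of dimension $d$ over a finite field of characteristic $p$, or
\item[(ii)] a variety of dimension $d-1$ over a number field.
\end{itemize}
A {\bf model} of $K$ is a normal integral scheme, projective over $\Z$, with function field $K$. A valuation is {\bf divisorial} if it comes from a codimension one point of a model. As in \cite{Ka}, the coefficients $\Z/n(i)$ are $\mu_n^{\otimes i}$ for the part of $n$ prime to the characteristic, and shifted logarithmic de Rham--Witt sheaves for the remaining part. In particular $H^2(K,\Z/n(1))$ is the $n$-torsion of $Br\,K$.

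Given $\alpha\in H^d(K,\Z/n(d-1))$ and $\xi\in H^{d+1}(K,\Z/n(d))$, one may ask whether the equation $\xi=\alpha\cup f$, with $f\in K^*$, satisfies a local-global principle. A principle of this kind is a key step in the computation of the $u$-invariant of function fields of $p$-adic curves by Parimala and Suresh \cite{PS10}. For $K$ of type (i), $d=2$ and $n=\ell$ a prime different from $p$, they proved it when $\alpha$ is a symbol \cite{PS16}. Pirutka \cite{Pi} extended it to every $\alpha$ of order $\ell$, assuming $\mu_\ell\subset K$. For $K$ of type (ii) and $d=2$, Suresh \cite{Su} treated symbols of prime order, under conditions at the points of residue characteristic $\ell$. These proofs use Saltman's analysis of the ramification of Brauer classes of prime order on surfaces. Over semi-global fields, Gosavi \cite{Go} obtained a version for composite $n$ by patching.

We prove the principle for both types of fields, in every dimension and for every $n$.

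\begin{theo}\label{lg}
Let $K$ be a finitely generated field of Kronecker dimension $d\geq2$ and let $n\geq 1$. Let $\alpha\in H^d(K,\Z/n(d-1))$ and $\xi\in H^{d+1}(K,\Z/n(d))$. Suppose that $\xi\in\alpha\cup K_v^*$ over the completion $K_v$, for every divisorial valuation $v$ of $K$. Then $\xi=\alpha\cup f$ for some $f\in K^*$.
\end{theo}

No roots of unity are required, $n$ may be divisible by the characteristic, and $K$ may be real. For $d=2$, the theorem applies to an arbitrary Brauer class over the function field of a curve over any global field. In the tame case one model is enough, as in \cite{Pi}:

\begin{theo}\label{onemodel}
Let $K$ be the function field of a smooth projective variety $X_0$ of dimension $d\geq 2$ over a finite field, and let $n$ be invertible in $K$. Suppose that $\alpha$ and $\xi$ are unramified outside a simple normal crossings divisor of $X_0$. If $\xi\in\alpha\cup K_x^*$ for all $x\in X_0^{(1)}$, then $\xi\in\alpha\cup K^*$.
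\end{theo}

We glue the local solutions into a line bundle on a model, and take for $f$ a section of a twist of this bundle which has a single zero on each curve in a certain finite list. Reciprocity then takes care of these zeros, as in Salberger's method \cite{Sa}. To conclude, we need to detect a class by its invariants along these curves. This is a refinement of Kato's Hasse principle, for which see \cite{Ka,KS,Ja}. We prove it by the Lefschetz method of Jannsen and Saito \cite{JS}, adapted to Galois alterations in order to allow wild coefficients.

Section \ref{snot} contains the notations and some facts on valuations. In section \ref{sample} we compute the top cohomology of the complement of a general ample divisor. Theorems \ref{lg} and \ref{onemodel} are proved in section \ref{slg}.

\section{Notations and first properties}\label{snot}

\subsection{Residues}

By the Chinese remainder theorem we may assume that $n$ is a power of a prime $\ell$. Put $\Lambda=\Q_\ell/\Z_\ell$ and $H^{i+1}(F)=H^{i+1}(F,\Lambda(i))$ for a field $F$. By the norm residue theorem (Bloch--Gabber--Kato if $\ell=\mathrm{char}\,F$), the $n$-torsion of this group is $H^{i+1}(F,\Z/n(i))$.

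A class {\bf vanishes at} a valuation $v$ if it vanishes over the henselization $K_v^h$. It vanishes at an ordering if it vanishes over the real closure. We call $f\in K^*$ a {\bf solution at} a valuation or an ordering if $\xi-\alpha\cup f$ vanishes there.

For $v$ divisorial, of any residue characteristic, there is Kato's residue
$$\partial_v:H^{d+1}(K)\to H^d(\kappa(v)),$$
which factors through $K_v^h$. The residues commute with corestrictions and form a complex on each model \cite{Ka,JSS}. In particular, residues along transversal divisors anticommute on classes unramified elsewhere. A {\bf flag} is a composite of $d$ successive divisorial valuations. Its residue field is finite, so that the iterated residue is an {\bf invariant} $H^{d+1}(K)\to\Lambda$. The invariant of a corestriction at a flag is the sum of the invariants at the flags above it.

We use two facts on orderings. If $i>\mathrm{cd}_\ell\,F(\sqrt{-1})$, a class in $H^i(F)$ vanishing at all orderings is zero \cite{Sc}. If a class vanishes at all orderings, so do its residues, as one sees by comparing the two lifts of an ordering of the residue field.

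\subsection{Valuations}

\begin{lem}\label{cont}
Let $v$ be a rank one valuation of $K$. There is a constant $N$ such that $\alpha\cup u=0$ in $H^{d+1}(F)$ for every henselian valued extension $F$ of $K_v^h$ and every $u\in F$ with $v(u-1)\geq N$.
\end{lem}
\begin{proof}
Take a finite separable extension $F'$ of $K_v^h$ which splits $\alpha$, and $z\in F'$ of nonzero trace. Hensel's lemma for the polynomial $t\mapsto \mathrm{Norm}(1+tz)-u$ shows that $u$ is a norm from $F'\otimes F$ if $v(u-1)$ is large.
\end{proof}

For $v$ divisorial, $H^{d+1}(K_v^h)$ injects into $H^{d+1}(K_v)$, by approximation over an excellent henselian discrete valuation ring. So the hypothesis of theorem \ref{lg} says that there is a solution at every divisorial valuation. It passes to finite extensions of $K$.

\begin{lem}\label{hens}
Let $v$ be a valuation of $K$, with residue field $\kappa$ of characteristic $p>0$ and value group $\Gamma$ of rational rank $c$.
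\begin{itemize}
\item[(i)] If $\trdeg\kappa<d-c$, then $H^{d+1}(K_v^h)=0$.
\item[(ii)] Otherwise $\Gamma\simeq\Z^c$ and $\kappa$ is finitely generated. Let $x_1,\dots,x_c\in K^*$ give a basis of $\Gamma$. Every class in $H^{d+1}(K_v^h)$ has the form $\chi\cup\{x_1,\dots,x_c\}\cup b$, where $\chi\in H^1(\FF_p)$ and $b$ is a sum of symbols of units. Sending it to $\chi\cup\bar b$ defines an isomorphism
$$\partial_v:H^{d+1}(K_v^h)\to H^{d+1-c}(\kappa).$$
\end{itemize}
\end{lem}
\begin{proof}
By Abhyankar's inequality $\trdeg\kappa\leq d-c$, and in case of equality $\Gamma$ and $\kappa$ are finitely generated. Let $F_\infty$ be the unramified extension of $K_v^h$ with residue field $\kappa_\infty=\kappa\overline\FF_p$, and let $\Delta\subset\hat\Z$ be its Galois group. The field $F_\infty$ has transcendence degree $d$ over $\overline\FF_p$, or $d-1$ over the strict henselization of $\Q$ at $p$. Hence $H^{d+1}(F_\infty)=0$ (see \cite{KK} if $\ell=\mathrm{char}\,K$). For any power $n'$ of $\ell$ we get
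$$H^{d+1}(K_v^h,\Z/n'(d))=H^1(\Delta,K^M_d(F_\infty)/n').$$
This is zero if the $\ell$-part of $\Delta$ is trivial, and is the group of coinvariants otherwise.

Principal units are norms in unramified extensions, so a symbol having such an entry is zero in the coinvariants. Modulo these symbols, $K_d^M(F_\infty)$ has a filtration with quotients $\wedge^i\Gamma\otimes K^M_{d-i}(\kappa_\infty)$, which splits if $\Gamma$ is free. Modulo $\ell$, the first factor vanishes for $i>c$ and the second for $d-i>\trdeg\kappa$. This proves (i). In case (ii) there remains
$$(K^M_{d-c}(\kappa_\infty)/n')_\Delta=H^{d+1-c}(\kappa,\Z/n'(d-c)).$$
An element of this group is the corestriction, from a constant extension, of some $\chi'\cup b'$ with $\chi'$ a character of a finite field. As $\chi'$ is the restriction of some $\chi\in H^1(\FF_p)$, the projection formula gives the stated form.
\end{proof}

For a composite of $c$ divisorial valuations, $\partial_v$ is the iterated residue, up to a sign determined by the orientation of the basis. In particular a class vanishes at a flag if and only if its invariant is zero.

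Let $\mathrm{Val}(K)$ be the space of all valuation rings of $K$. With the Zariski topology, it is the inverse limit of the models, and specialization is refinement of valuations. It is compact for the constructible topology. Every nontrivial valuation has a unique rank one coarsening. For $\eta\in H^{d+1}(K)$, let $B(\eta)$ be the set of nontrivial valuations at which $\eta$ does not vanish.

\begin{lem}\label{compact}
The set of valuations at which $\eta$ vanishes is stable under refinement, and is open for the constructible topology. If $\eta$ vanishes at all orderings, then $B(\eta)$ is compact for this topology.
\end{lem}
\begin{proof}
If $v$ refines $w$, then $K_w^h\subset K_v^h$. If $\eta$ vanishes at $v$, it vanishes generically on an \'etale scheme over some model, to which the center of $v$ lifts with the same residue field. This lifting property holds on a constructible set containing the center, which proves the openness.

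For compactness, it suffices to find a dense open subset of a model such that $\eta$ vanishes at every nontrivial $v$ centered on it. In type (i), lemma \ref{hens} for the trivial valuation gives $\eta=\chi\cup b$. We take an open set on which the entries of $b$ are units; the proof of that lemma applies, since $\trdeg\kappa(v)<d$. In type (ii), we take an open set on which $\ell$ is invertible and to which $\eta$ extends. Then $\eta$ comes from $H^{d+1}(\OO_v^h,\Lambda(d))=H^{d+1}(\kappa(v))$. This group is detected by the orderings of $\kappa(v)$, and these lift to $K_v^h$.
\end{proof}

\subsection{Galois models}

A {\bf Galois model} of $K$ consists of a model $X$, a finite surjective morphism $\pi:Y\to X$ with $Y$ regular and integral, a finite group $G$ acting on $Y$ over $X$ with $Y/G\to X$ radicial, and a simple normal crossings divisor $D=\sum D_i$ on $Y$. Each $D_i$ is required to be regular and $G$-stable, but not connected. We write $L$ for the function field of $Y$, and $U=X\setminus\pi(D)$.

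By de Jong's theorem (\cite[5.13, 5.15]{dJ}, see also \cite[\S4.1]{CD}), given a dense open subset of a model, there is a Galois model such that $X$ dominates this model and $U$ maps into this subset. Here $X$ is the space $Y/G$ with the sheaf $\OO_{Y/G}\cap K$. In type (ii) we always take $\ell$ invertible on $U$.

A class in $H^{i+1}(K)$ is {\bf defined on} $U'\subset U$ if it comes from $H^{i+1}(U',\Lambda(i))$. For $\ell=\mathrm{char}\,K$ this group is to be read as $H^1_{\text{\'et}}(U',\mathbb G_m^{\otimes i}\otimes\Lambda)$. For $\alpha$ we require this with $\Z/n$ in place of $\Lambda$. Every class is defined on some dense open set.

Put $R=\FF_p$ in type (i), and $R=\Z_p$, for a given prime $p$, in type (ii). Let $R_r$ be the unramified extension of $R$ of degree $r$. We use the same terminology after base change to $R_r$, the function fields becoming finite products of fields.

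\begin{lem}\label{lift}
Let $U'\subset U_{R_r}$ be an affine open set and let $\eta$ be a class of degree $d+1$ defined on $U'$. Then $\eta=\cores\tilde\eta$ with $\tilde\eta$ defined on $\pi^{-1}(U')$. The same holds for $U'\subset U_\Q$ affine, if $K$ contains an imaginary quadratic field.
\end{lem}
\begin{proof}
We have $\mathrm{cd}_\ell\,U'\leq d+1$ by the affine Lefschetz theorem of Artin and Gabber \cite[XV]{ILO}, and $\mathrm{cd}_\ell\,U'\leq1$ if $\ell=\mathrm{char}\,K$. So $H^{d+1}(U',\Lambda(d))$ is divisible. Write $\eta=[L:K]\eta'$ and take $\tilde\eta=\pi^*\eta'$.
\end{proof}

The {\bf strata} are the connected components of $Y$ and of the intersections of the $D_i$. A stratum of dimension zero is a {\bf corner}. Let $C$ be a stratum of dimension one and $y\in C$ a closed point. The $d-1$ divisors containing $C$, in the order of their indices, followed by $y$, define a flag of $L$. We write $\inv_{C,y}$ for the invariant at this flag, and also for the invariant at its restriction to $K$. Thus
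\begin{equation}\label{orbit}
\inv_{C,y}(\cores\tilde\eta)=\sum_{(C',y')\in G\cdot(C,y)}\inv_{C',y'}(\tilde\eta).
\end{equation}

\begin{lem}\label{corner}
Let $\eta\in H^{d+1}(K)$ be defined on $U$ near $\pi(y)$. If $y$ is not a corner, then $\inv_{C,y}(\eta)=0$. The same holds if $y$ is a corner and $\eta$ vanishes at the restriction to $K$ of the divisorial valuation $\ord_y$.
\end{lem}
\begin{proof}
Apply lemma \ref{lift} and (\ref{orbit}). In the first case the residue of $\tilde\eta$ along $C$ is unramified at $y$, because the residues form a complex. In the second case, blow up the orbit of $y$. The last divisor of the flag becomes the exceptional divisor. Moving it to the first place changes all terms of (\ref{orbit}) by the same sign, and gives the invariant of $\eta$ at a flag refining $\ord_y$.
\end{proof}

\section{The complement of an ample divisor}\label{sample}

\subsection{\'Etale homology}

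Let $S=\Spec R$. For a scheme $V$ over $\Z_p$, write $V_s$ and $V_k$ for its fibres over $\FF_p$ and $k=\Q_p$. We count dimensions in the arithmetic way: a $k$-variety of usual dimension $e$ has dimension $e+1$.

For $g:V\to S$ separated of finite type, put $\DD_V=Rg^!\DD_S$ and $H_i(V,\Z/n)=H^{1-i}(V,\DD_V)$. Here $\DD_S$ is $\Z/n$ for $R=\FF_p$, and is the complex $\Z/n(1)'[2]$ of \cite{JSS} for $R=\Z_p$. We also use the limits with coefficients $\Lambda$ and $\Q_\ell$. We need the following properties \cite{JSS}.
\begin{itemize}
\item There are localization sequences, whose boundary maps induce Kato's residues up to sign.
\item Let $V$ be regular of dimension $m$. If $V$ lies over $\FF_p$, or if $\ell$ is invertible on $V$, then $H_i(V,\Z/n)=H^{2m+1-i}(V,\Z/n(m))$.
\item For $V$ over $\FF_p$ and $\ell=p$, the complex $\DD_V$ is the Gersten complex of logarithmic forms of top degree, the points of dimension $i$ being placed in degree $-i$.
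\item By duality on $S$, the boundary $H_{i+1}(V_k,\Z/n)\to H_i(V_s,\Z/n)$ is dual to the specialization map of finite groups
$$H^i_c(V_s,\Z/n)=H^i(S,Rg_!\Z/n)\to H^i_c(V_k,\Z/n).$$
\end{itemize}

\begin{lem}\label{affine}
Let $W$ be a regular affine $S$-scheme of finite type and pure dimension $m$, which either lies over $\FF_p$ or is flat over $\Z_p$. In the flat case with $\ell=p$, suppose that $(W_s)_{\rm red}$ is a simple normal crossings divisor. Then $H_i(W,\Z/\ell)=0$ for $i<m$.
\end{lem}
\begin{proof}
Outside the flat case with $\ell=p$, this follows from the bounds on cohomological dimension used in lemma \ref{lift}. In that case put $e=m-1$; the coefficients are $\Z/p$. By Mayer--Vietoris, $\DD_{W_s}$ is concentrated in degree $-e$. Let $\mathcal N$ be its cohomology sheaf. We get $H_i(W_s)=0$ for $i<e$, and also $H_i(W_k)=0$ for $i<m$. It remains to prove that $H_m(W_k)\to H_e(W_s)$ is onto.

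{\it Step 1: surjectivity on an \'etale neighbourhood of $W_s$.} Let $j:W_k\to W$ be the inclusion. We have $R^ij_*\mu_p^{\otimes m}=0$ for $i>m$, since its stalks are limits of cohomology groups of affine varieties of usual dimension $e$ over $k^{nr}$.

The residue $R^mj_*\mu_p^{\otimes m}\to\mathcal N$ is surjective. Indeed, let $t_i$ be local equations of the components of $W_s$. A local section of $\mathcal N$ has iterated residues along the intersections $\{t_i=0,\ i\in I\}$. Choose $I$ of maximal cardinality with a nonzero residue. This residue is a regular logarithmic form, so locally it is a sum of symbols of units. Lift these units, multiply by the symbol of the $t_i$, $i\in I$, and subtract the image. This removes the residue for $I$ and changes no other residue of the same or greater depth, so we conclude by induction.

Therefore $\DD_W|_{W_s}$ lies in degrees $\leq-m$. Let $W^h$ be the henselization of $W$ along $W_s$. By \cite{Ga}, and since $\mathrm{cd}_p\,W_s\leq 1$,
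$$H^{1-e}(W^h,\DD_W)=H^{2-m}(W_s,\DD_W|_{W_s})=0.$$
So the finite group $H_e(W_s)$ dies in $H_e(W')$ for all sufficiently small affine \'etale neighbourhoods $W'$ of $W_s$. Dually, $H^e_c(W_s)\to H^e_c(W'_k)$ is injective.

{\it Step 2: deformation of $W'$ to $W$.} Henselization commutes with the closed immersion $\{\tau=p\}\subset W\times\A^1_\tau$. So we may take $W'$ to be the fibre at $\tau=p$ of an affine \'etale neighbourhood $\mathcal W$ of $\{\tau=0\}$ in $W\times\A^1_\tau$. The fibre of $g:\mathcal W\to\A^1_S$ at $\tau=0$ is $W$.

As $g$ is affine and $\mathcal W_k$ is smooth, $Rg_!\Z/p\,[e+1]$ lies in perverse degrees $\geq0$ on $\A^1_k$ \cite[4.1.2]{BBD}. Thus, on $\A^1_k$, we have $R^ig_!\Z/p=0$ for $i<e$, and every stalk of $\mathcal F=R^eg_!\Z/p$ injects into the generic stalk.

Let $\mathbf A$ be the henselization of $\A^1_S$ at the point $p=\tau=0$. An element $\theta$ of $H^e_c(W_s)=H^e(\mathbf A,Rg_!\Z/p)$ gives a section of $\mathcal F$ over the irreducible scheme $\mathbf A[1/p]$. Its values at $\tau=0$ and $\tau=p$ are the specializations of $\theta$ to $W_k$ and to $W'_k$. If the first is zero, the section is generically zero, so the second is zero too. Then $\theta=0$ by step 1. Thus $H^e_c(W_s)\to H^e_c(W_k)$ is injective, as required.
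\end{proof}

\subsection{General divisors}

Let $\MM$ be an ample line bundle on a projective $S$-scheme, generated by sections $s_0,\dots,s_N$. For $a\in R_r^N$, let $E_a$ be the zero scheme of $s_0+\sum_{i\geq1} a_is_i$. We say that a property holds for {\bf general} $a$ if the classes in $(R_r/p^2)^N$ all of whose lifts have the property form a subset whose density tends to $1$ as $r\to\infty$.

Our linear systems will be pulled back by a wildly ramified map, so the general $E_a$ need not be regular. The next lemma replaces Bertini's theorem. Its use of general lifts to control inertia is in the spirit of \cite{Bo}.

\begin{lem}\label{bertini}
Let $T$ be a connected regular projective $S$-scheme of dimension $m\geq2$, with $\MM$ and $s_i$ as above. Let $\lambda\neq p$ be a prime. Then $H_m(T_{R_r}\setminus E_a,\Q_\lambda)=0$ for general $a$.
\end{lem}
\begin{proof}
We may assume that $T$ is flat over $S$, by taking $R=\FF_p$ if it is vertical. The universal divisor $\mathcal E\subset T\times\A^N$ is open in a projective bundle over $T$, hence regular. Let $g:\mathcal E\to\A^N_S$ be the projection, and $\mathcal K=Rg_*\Z/\lambda$. We claim that, for general $a$, the purity map
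\begin{equation}\label{pur}
a^*\mathcal K(-N)[-2N]\to a^!\mathcal K
\end{equation}
is an isomorphism. Over $\FF_p$ this holds on the open set where $\mathcal K$ is lisse.

Over $\Z_p$, let $i$ and $j$ be the inclusions of the special and generic fibres. On a neighbourhood $O$ of the generic point of $\A^N_{\FF_p}$, the complex $\mathcal K$ is an iterated extension of shifts of $i_*\LL'$ and $Rj_*\LL$, with $\LL'$, $\LL$ and $i^*Rj_*\LL$ lisse. The claim is clear for $i_*\LL'$. For $Rj_*\LL$ it says that
$$R\Gamma(\Pi,\LL)\to R\Gamma(I_a,\LL)$$
is an isomorphism. Here $\Pi$ is the fundamental group of the generic fibre of the strict localization of $O$ at $a \bmod p$, and $I_a$ is the inertia group of $R_r[1/p]$.

Let $I$ be the inertia group at the generic point of $O_s$. Since $i^*Rj_*\LL$ is lisse, $R\Gamma(\Pi,\LL)=R\Gamma(I,\LL)$. After shrinking $O$, choose a finite \'etale Galois cover $O'\to O_k$, with group $\Phi$, which trivializes $\LL$ and such that $H^1(\bar I,\LL)=H^1(I,\LL)$ for the image $\bar I$ of $I$ in $\Phi$. Shrinking again, we may assume that the image of $\Pi$ is $\bar I$, up to conjugacy. For both $I$ and $I_a$, the cohomology of $\LL$ lies in degrees $0$ and $1$, with the same dimension in both degrees. As inflation is injective on $H^1$, it suffices to show that $I_a$ surjects onto $\bar I$ for general $a$.

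Let $J\subset\Phi$ be a subgroup with $|J|<|\bar I|$. If $I_a$ has image $J$, then $a$ lifts to an unramified point of the normalization of $O$ in $O'/J$. By N\'eron smoothening \cite[3.1, Theorem 3]{BLR}, all these points factor through one smooth $\Z_p$-scheme $O_J\to O$ of finite type with generic fibre $O'/J$. This map is \'etale at no point of the special fibre, since $\bar I$ has no fixed point on $\Phi/J$. Hence its tangent maps there have nonzero kernels. The points of $O_J$ and of $O$ with values in $W_2(\overline\FF_p)$ form varieties of dimension $2N$, and the map between them has a fibre of positive dimension through every point. So its image lies in a proper closed subset, which a general $a$ avoids. This proves the claim.

By d\'evissage, (\ref{pur}) holds with coefficients $\Z/\lambda^i$ for all $i$. Purity on $\mathcal E$ and proper base change now give
$$H_{m-1}(E_a,\Q_\lambda)=H^m((E_a)_s,\Q_\lambda(m-1)),\qquad H_m(T,\Q_\lambda)=H^{m+1}(T_s,\Q_\lambda(m)),$$
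where $T$ stands for $T_{R_r}$. The geometric $H^i$ of a proper variety over a finite field has weights $\leq i$ \cite{De}. So the second group is zero, and so is the first if $m\geq3$. If $m=2$ and $R=\Z_p$, the first group is zero because $(E_a)_s$ is finite. If $m=2$ and $R=\FF_p$, then $E_a$ is irreducible on each geometric component of $T$, by Bertini's irreducibility theorem. The first group then has a basis of classes of points, one for each component of $T$, and it injects into $H_1(T,\Q_\lambda)$. In all cases the localization sequence concludes the proof.
\end{proof}

\subsection{Detection of classes}

Take a Galois model, and $\MM,s_0,\dots,s_N$ as above on $X_R$. In this subsection we extend scalars to $R_r$, we write $E$ for $E_a$ and for its inverse image in $Y$, and we put $V=Y\setminus(D\cup E)$. For general $a$, the divisor $E$ contains no stratum.

Let $\mathcal Q$ be the finite set consisting of the corners and of the points of $E$ on the one-dimensional strata. Let $\mathcal C$ be the set of one-dimensional strata which lie over $\FF_p$. For $Q\in\mathcal Q$ put $\inv_Q=\inv_{C,Q}$, where $C$ is cut out by the first $d-1$ divisors $D_i$ through $Q$. For any $C\ni Q$ we have $\inv_{C,Q}=\epsilon(C,Q)\inv_Q$ on $H_d(V,\Lambda)$, with a sign depending only on the indices of the divisors. Define
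$$\delta:\Z^{\mathcal Q}\to\Z^{\mathcal C},\qquad \delta(Q)=\sum_{C\ni Q}\epsilon(C,Q)\,C.$$
This map is $G$-equivariant. It is surjective, because $E$ meets every $C\in\mathcal C$ at a point which is not a corner.

\begin{prop}\label{exact}
For general $a$, the invariants give an exact sequence
$$0\to H_d(V,\Lambda)\to\Lambda^{\mathcal Q}\stackrel{\delta}{\to}\Lambda^{\mathcal C}\to0.$$
\end{prop}
\begin{proof}
Put $\mathcal Z(Y,D)=\ker(\delta:\Z^{\mathcal Q}\to\Z^{\mathcal C})$. By reciprocity on the curves of $\mathcal C$, the invariants take values in $\mathcal Z(Y,D)\otimes\Lambda$. Fix a prime $\lambda\neq p$, with $\lambda=\ell$ if $\ell\neq p$. Take $a$ satisfying lemma \ref{bertini} for all strata of dimension at least $2$. We claim that:
\begin{enumerate}
\item $H_i(V,\Z/\ell)=0$ for $i<d$, and $H_d(V,\Z/\ell)\to\mathcal Z(Y,D)/\ell$ is onto;
\item $\dim H_d(V,\Q_\lambda)\leq\mathrm{rank}\,\mathcal Z(Y,D)$.
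\end{enumerate}
We prove this for every intersection of the $D_i$ of positive dimension in place of $Y$, equipped with any subfamily of the remaining divisors.

In dimension one, $V$ is a union of affine curves over finite fields and of spectra of local fields or of their rings of integers, and the claims follow from class field theory. In higher dimension with $D$ empty, they are lemmas \ref{affine} and \ref{bertini}. Lemma \ref{affine} does apply, since the original divisor $D$ contains the special fibre when $R=\Z_\ell$.

Otherwise write $D=D_1+D'$, $V'=Y\setminus(D'\cup E)$ and $V''=D_1\cap V'$. We separate the points and curves lying on $D_1$ from the others. Since the maps $\delta$ are onto, we get an exact sequence
$$0\to\mathcal Z(Y,D')\to\mathcal Z(Y,D)\to\mathcal Z(D_1,D'|_{D_1})\to0.$$
The invariants are compatible, up to sign, with this sequence and with the localization sequence
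$$H_i(V')\to H_i(V)\to H_{i-1}(V'')\to H_{i-1}(V')$$
for $i=d$. Both claims follow by induction on the dimension and on the number of divisors.

By claim 1, $H_d(V,\Lambda)$ is divisible, and its $\ell$-torsion surjects onto that of $\mathcal Z(Y,D)\otimes\Lambda$. It therefore suffices to show that its corank is at most the rank of $\mathcal Z(Y,D)$. For $\ell\neq p$ this is claim 2.

For $\ell=p$, the scheme $V$ is a smooth affine variety over $\FF_p$ or $\Q_p$, of usual dimension $e$, say. By duality, the corank is the dimension of the Galois invariants of $H^e_c(\overline V,\Q_p)$, and the dimension in claim 2 is the same number for $\Q_\lambda$. These numbers are equal. Over $\Q_p$ this is a theorem of Berkovich \cite{Be}: for every coefficient prime, including $p$, the invariants are the compactly supported cohomology of the topological space underlying $V^{an}$. Over $\FF_p$, compute $H^e_c$ from proper hypercoverings of $Y$ and $D\cup E$ by smooth projective varieties. By \cite{De,KM}, the Frobenius eigenvalue $1$ occurs only in their groups $H^0$, for either prime. These groups form a complex defined over $\Q$, on which Frobenius has finite order, and the equality follows.
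\end{proof}

\begin{prop}\label{detect}
Let $a$ satisfy proposition \ref{exact}, and let $\eta$ be a class of degree $d+1$ defined on $U_{R_r}\setminus E$. If $\inv_Q(\eta)=0$ for all $Q\in\mathcal Q$, then $\eta$ vanishes at the generic points of $X_{R_r}$.
\end{prop}
\begin{proof}
The scheme $U_{R_r}\setminus E$ is affine, because its finite cover $V$ is. So $\eta=\cores\tilde\eta$ with $\tilde\eta\in H_d(V,\Lambda)$. For the stabilizer $G_C$ of a curve we have $H_1(G_C,\Lambda)=G_C^{ab}\otimes\Lambda=0$. Hence $H_1(G,\Lambda^{\mathcal C})=0$, and
$$H_d(V,\Lambda)_G\to(\Lambda^{\mathcal Q})_G$$
is injective. By (\ref{orbit}), $\tilde\eta$ maps to zero on the right. Since the corestriction factors through the coinvariants, $\eta=0$.
\end{proof}

\begin{cor}\label{flags}
If $\eta\in H^{d+1}(K)$ vanishes at all flags of residue characteristic $p$, then it vanishes over the total ring of fractions of $K\otimes R$.
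\end{cor}
\begin{proof}
Take a Galois model with $\eta$ defined on $U$, any very ample $\MM$, and $r$ large and prime to $\ell$. The flags attached to $\mathcal Q$ restrict to flags of $K$. Apply proposition \ref{detect}, and then the corestriction from $R_r$ to $R$.
\end{proof}

\section{The local-global principle}\label{slg}

\subsection{Plan of the proof}

We proceed in three steps.
\begin{enumerate}
\item We find solutions at all rank one valuations and at the orderings.
\item By compactness, we find finitely many functions such that, at any nontrivial valuation, those of least value are solutions. They generate a line bundle on a Galois model.
\item We choose a section $f$ of a twist of this bundle such that proposition \ref{detect} applies to $\xi-\alpha\cup f$.
\end{enumerate}

\subsection{Valuations which are not divisorial}

\begin{lem}\label{tame}
Let $K$ be the function field of a smooth projective variety $X_0$ over a field in which $n$ is invertible. Suppose that $\alpha$ and $\xi$ are unramified outside a simple normal crossings divisor, and that $\xi\in\alpha\cup K_x^*$ for all $x\in X_0^{(1)}$. Then there is a solution at every nontrivial valuation which is trivial on the ground field.
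\end{lem}
\begin{proof}
Let $z$ be the center of the valuation. Choose regular parameters $x_1,\dots,x_c$ at $z$ which include the equations of the ramification divisor. Consider the classes over $\mathrm{Frac}\,\OO_z^h$ that are unramified outside $x_1\cdots x_c=0$. By the Gersten resolution (see \cite{CT}) and induction on the number of divisors, they are sums of products of classes of $\kappa(z)$ with symbols in distinct $x_i$. Hence they inject into the cohomology of $F=\kappa(z)((x_c))\cdots((x_1))$.

The field $F$ contains the completion of $K$ along $x_1=0$, so $\xi=\alpha\cup f$ over $F$. Modulo $F^{*n}$, we may take for $f$ a monomial in the $x_i$ times a unit of $\OO_z$. Then $\xi=\alpha\cup f$ over $\mathrm{Frac}\,\OO_z^h$, which is contained in the henselization at our valuation.
\end{proof}

\begin{prop}\label{rankone}
Under the hypotheses of theorem \ref{lg} or of theorem \ref{onemodel}, there is a solution at every rank one valuation $w$ of $K$.
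\end{prop}
\begin{proof}
Lemma \ref{tame} covers theorem \ref{onemodel}. With Hironaka's theorem, it also covers the valuations of residue characteristic zero. Let $w$ have residue field $\kappa$ of characteristic $p$. We may assume that we are in case (ii) of lemma \ref{hens}, and that $c\geq2$, since otherwise $w$ is divisorial. As $K$ is dense in $K_w^h$, lemma \ref{cont} allows us to replace $K$ by a finite extension inside $K_w^h$. So in type (ii) we may assume that $K$ contains an imaginary quadratic field.

Take $x_1,\dots,x_c$ as in lemma \ref{hens}. Choose a Galois model such that $\alpha$ and $\xi$ are defined on $U$, the $x_i$ (and $p$ in type (ii)) are units on $U$, and the center $x$ of $w$ on $X$ has residue field $\kappa$. Extend $w$ to $L$. Its center $y$ has codimension $c$. Since the $w(x_i)$ are independent, $y$ lies on $c$ components of $D$, whose equations $y_1,\dots,y_c$ have independent values. We call {\it monomial} a product $t$ of a unit of $\OO_{X,x}$ and of integral powers of the $x_i$. Its {\it exponent} is $(\ord_{y_i}t)_i\in\Z^c$.

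Let $\mathcal T$ be the compact space of total orderings of the group $\Z^c$ for which $\mathbb N^c\geq0$. Each $\nu\in\mathcal T$ defines a valuation of $L$, monomial in the $y_i$, with residue field $\kappa(y)$. The map $\mathcal T\to\mathrm{Val}(K)$ is continuous for the constructible topology. The vectors $\omega\in\R_{>0}^c$ with $\Q$-independent coordinates give a dense subset of $\mathcal T$, and $w$ comes from such a vector $\omega_0$.

\smallskip
{\it Step 1. On $K$, every $\nu\in\mathcal T$ has residue field $\kappa$ and value group generated by the $\nu(x_i)$.}
The residue field and the value group contain these, so the ramification index and the residue degree in $L/K$ satisfy $e_\nu\leq e_w$ and $f_\nu\leq f_w$. The number $h$ of extensions of $\nu|_K$ to $L$ is the cardinality of $G\cdot y$, because the stabilizer of $y$ preserves each $D_i$. By the generalized stability theorem \cite{Ku}, valuations with equality in Abhyankar's inequality have no defect, so $he_\nu f_\nu=[L:K]$ for all $\nu$. The inequalities are therefore equalities.

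Lemma \ref{hens} now defines $\partial_\nu\eta\in H^{d+1-c}(\kappa)$ for $\eta\in H^{d+1}(K)$. This is locally constant in $\nu$. Indeed, in the expression given by that lemma we may take the entries of $b$ in $\OO_{X,x}^*$, and $\chi$ induced by a character of the prime field. The expression then remains valid near $\nu$, by lemma \ref{compact}.

\smallskip
{\it Step 2. If $\eta$ is defined on $U$ near $x$, then $\partial_\nu\eta$ is constant on $\mathcal T$. If $t$ is a monomial, then $\partial_\nu(\alpha\cup(1+t))$ is constant on $\{\nu:\nu(t)>0\}$.}
We prove the second assertion; the first is proved in the same way, with the whole orthant. Let $\gamma$ be the exponent of $t$. By lemma \ref{lift}, $\alpha\cup(1+t)=\cores\tilde\eta$, where $\tilde\eta$ is unramified near $G\cdot y$ outside $D$ and $\{1+t=0\}$. Subdivide the cone $\{\omega\geq0,\ \langle\omega,\gamma\rangle\geq0\}$ into regular cones, so finely that our function is constant on each maximal cone. This defines a regular toroidal scheme over $\OO_{Y,y}$.

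Two adjacent maximal cones correspond to the points $0$ and $\infty$ of a line $\mathbb P^1_{\kappa(y)}$. This line is the intersection of $c-1$ boundary divisors, and $t$ vanishes on it. The iterated residue of $\tilde\eta$ along the line is thus unramified outside $0$ and $\infty$, so its residues at these two points are opposite. The two corresponding valuations of rank $c$ belong to the two cones, and they define opposite orientations of $\Z^c$. The same holds at the conjugates of $y$. Taking corestrictions, we find the same value of $\partial_\nu(\alpha\cup(1+t))$ on both cones.

\smallskip
{\it Step 3.} Choose $N>0$ as in lemma \ref{cont} for all the valuations $\ord_{y_i}$. Suppose that the exponent of a monomial $t$ has a coordinate $\gamma_i\geq N$. Then $\alpha\cup(1+t)$ vanishes at the elements of $\mathcal T$ which refine $\ord_{y_i}$. By step 2, it vanishes at every $\nu$ with $\nu(t)>0$.

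On the other hand, only finitely many $\gamma\in\Z^c$ with all $\gamma_i<N$ are positive somewhere on a given compact subset of $\R^c_{>0}$. So there is a neighbourhood $\Theta$ of $\omega_0$ such that any such $\gamma$ which is positive somewhere on $\Theta$ is positive at $\omega_0$.

A rational point in the interior of $\Theta$ defines a divisorial valuation. Let $f$ be a solution there. It is a solution at the refinements of this valuation, and hence, by lemma \ref{compact}, at some $\omega\in\Theta$ with independent coordinates. By step 1 we can remove leading terms successively, and write
$$f=t_0(1+t_1)\cdots(1+t_q)\,u$$
with monomials $t_i$ such that $\omega(t_i)>0$ for $i\geq1$. We can make $\omega(u-1)$ arbitrarily large. Indeed, $f/t_0$ lies in the local ring at the center of $\omega$ on some toroidal modification, and the whole process takes place in this ring, whose values form a discrete subset of $\R$. So we may assume that $\alpha\cup u$ vanishes at $\omega$.

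Delete $u$, and delete the factors $1+t_i$ for which the exponent of $t_i$ has a coordinate $\geq N$. The remaining product $f'$ is still a solution at $\omega$. Its factors $1+t_i$ satisfy $\omega_0(t_i)>0$. By step 2,
$$\partial_{\omega_0}(\xi-\alpha\cup f')=\partial_\omega(\xi-\alpha\cup f')=0,$$
so $f'$ is a solution at $w$.
\end{proof}

From now on we use only the conclusion of proposition \ref{rankone}.

\subsection{Orderings}

\begin{lem}\label{real}
For every rank one valuation $w$, there is a solution at $w$ which is also a solution at all orderings of $K$.
\end{lem}
\begin{proof}
We may assume that $\ell=2$ and that $K$ is real. Let $A$ be the open and closed set of orderings at which $\alpha\neq0$. A solution at a valuation is a solution at every compatible ordering. Since $d\geq2$, the orderings compatible with some rank one valuation are dense. So $\xi$ vanishes outside $A$, and a solution at all orderings is a function with a prescribed, locally constant sign on $A$.

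By Br\"ocker's separation theorem \cite[IV.7]{ABR}, such a function exists if it exists on each finite subspace of the space of orderings. A finite subspace is the direct sum of its connected components, so these can be treated separately. By the trivialization theorem for fans \cite[VI.1]{ABR}, the orderings of a component with more than one element are all compatible with one nontrivial valuation, hence with one of rank one. Therefore there is a solution $f_0$ at all orderings.

Let $f_0g$ be a solution at $w$. The set of orderings in $A$ at which $g<0$ is compact, and none of them is compatible with $w$. For each of them, the convex hull of $\OO_w$ is a ring strictly containing $\OO_w$, hence is $K$. So we can find $h$ with $w(h)$ arbitrarily large and $g+h^2>0$ at this ordering. Finitely many such elements $h_i$ suffice for the whole set, and $f_0(g+\sum h_i^2)$ has the required properties.
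\end{proof}

\subsection{Gluing the local solutions}

\begin{prop}\label{glue}
There are finitely many $f_j\in K^*$, each a solution at all orderings, such that for every nontrivial valuation $v$, every $f_j$ with $v(f_j)$ minimal is a solution at $v$.
\end{prop}
\begin{proof}
Let $g$ run over the solutions at all orderings. The sets $B(\xi-\alpha\cup g)$ are compact for the constructible topology. So their Zariski closures consist of the refinements of their elements. These closures have empty intersection, by lemma \ref{real} applied to rank one coarsenings. Hence there are finitely many $g_i$ such that the closures of the sets $B_i=B(\xi-\alpha\cup g_i)$ have empty intersection.

As $\mathrm{Val}(K)$ is the limit of the models, the images $Z_i$ of these closures in a suitable model are closed sets with empty intersection. On this model take an ample divisor $H$, and nonzero sections $h_{ik}\in K$ of $\OO(H)$ which generate $I_{Z_i}(H)$. All together, they generate $\OO(H)$.

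Let $v\in B_i$, and let $w\in B_i$ be its rank one coarsening. The center of $w$ lies in $Z_i$. So for some $(i',k')$ we have $w(h_{ik})>w(h_{i'k'})$ for all $k$. For large $M$, the inequalities
$$v(h_{ik})>v(h_{i'k'}),\qquad v(g_ih_{ik}^{nM})>v(g_{i'}h_{i'k'}^{nM})$$
hold for all $k$, since they hold for $w$. They define constructible sets which increase with $M$. By compactness, one $M$ works for all $i$ and all $v\in B_i$. We take for the $f_j$ the functions $g_ih_{ik}^{nM}$.
\end{proof}

\subsection{Choice of $f$}

\subsubsection{The linear system}

Choose a Galois model such that $\alpha$ and $\xi$ are defined on $U$, the $f_j$ are units on $U$, and the fractional ideal $\mathcal J=\sum f_j\OO_X$ is invertible. Let $Z\subset X$ be the reduced union of the images of the one-dimensional strata, and let $\tilde Z$ be its normalization.

In type (i) put $\mathcal P=\{p\}$. In type (ii), let $\mathcal P$ be a finite set of primes, containing $\ell$, outside of which the following holds:
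\begin{itemize}
\item all the strata, and $Z$, are smooth over $\Z$;
\item for the inclusion $\iota:U\to X$, the sheaves $R^i\iota_*\Z/\ell$ commute with base change and vanish for $i\geq d$.
\end{itemize}
The second condition can be met by Deligne's generic base change theorem. Indeed $\iota$ is affine, so the vanishing holds on the variety $X_\Q$, whose usual dimension is $d-1$.

Let $\Sigma\subset Z$ be a finite set of closed points. We require it to contain the images of the corners, the singular points of $Z$, a point of each vertical component, and the points of the horizontal components above $\mathcal P$. For $x\in\Sigma$ choose a generator $f_{j(x)}$ of $\mathcal J_x$. By lemma \ref{cont}, there is $M\geq1$ such that, for each corner $y$, the class $\alpha\cup u$ vanishes at $\ord_y$ for all $u\in1+\mathfrak m_{\pi(y)}^M$. This remains true after an unramified extension of scalars. Choose an ideal $\mathcal I\subset\prod_{x\in\Sigma}\mathfrak m_x^M$, with cosupport $\Sigma$, whose image in $\OO_Z$ is an ideal $\mathfrak f$ of $\OO_{\tilde Z}$.

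Let $H$ be a large multiple of an ample Cartier divisor whose support avoids $\Sigma$, and put $\MM=\mathcal J(nH)\subset K$. By Serre's theorems we may assume that $\MM$ is ample, that $\mathcal I\MM$ is globally generated, that
\begin{equation}\label{res}
H^0(X,\mathcal I\MM)\to H^0(\tilde Z,\mathfrak f\MM)
\end{equation}
is onto, and that there is $s_0\in H^0(X,\MM)$ congruent to $f_{j(x)}$ modulo $\mathcal I\MM$ at each $x\in\Sigma$. Let $s_1,\dots,s_N$ be a basis of $H^0(X,\mathcal I\MM)$ over $\FF_p$ or $\Z$. The sections $s_0,\dots,s_N$ generate $\MM$.

Let $r\neq\ell$ be a large prime. In type (i) put $\OO'=\FF_{p^r}$. In type (ii) let $\OO'$ be the ring of integers of a number field of degree $r$ in which the primes of $\mathcal P$ are inert. After base change to $\OO'$, the strata remain irreducible, the base change of $\tilde Z$ is normal, and we have a Galois model of the field $K'=K\otimes\OO'$. For $a\in\OO'^N$ put
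$$f=s_0+\sum_{i\geq1}a_is_i\in K',$$
and let $E=E_a$ be the zero scheme of $f$ as a section of $\MM$. It does not meet $\Sigma$.

\subsubsection{The section}

\begin{prop}\label{choice}
For $H$ and then $r$ large enough, there is $a\in\OO'^N$ such that:
\begin{itemize}
\item[(i)] $a$ satisfies proposition \ref{exact} at each $p\in\mathcal P$;
\item[(ii)] on each component of $\tilde Z_{\OO'}$, the divisor $E$ is one reduced closed point;
\item[(iii)] $f$ is a solution at all orderings of $K'$.
\end{itemize}
\end{prop}
\begin{proof}
Consider a vertical component of $\tilde Z_{\OO'}$, of genus $g$, with field of constants $\FF_q$. Let $m$ be the degree of $\MM$ on it, and put $g'=g+\deg\mathfrak f-1$. We take $H$ so large that $m>2g'$. The sections congruent to $s_0$ modulo $\mathfrak f$ correspond bijectively to the effective divisors in one ray class, and there are $q^{m-g'}$ of them. The ray class group of degree zero has $(1+o(1))q^{g'}$ elements as $q\to\infty$. By Weil's bound for ray class characters, the number of prime divisors in our class is
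$$(1+o(1))\,q^{m-g'}/m+O(q^{m/2}).$$
So their proportion tends to $1/m$ as $r\to\infty$.

As (\ref{res}) is onto, these conditions on $a \bmod p$ are independent for the different vertical components over $p$. Their joint density is thus bounded below, whereas the density of (i) tends to $1$. For $r$ large we obtain a class of $a$ modulo $b=\prod_{p\in\mathcal P}p^2$ which ensures (i), and (ii) for the vertical components. In type (i) this ends the proof.

In type (ii), we first find a nonempty open cone $\Theta\subset H^0(X_{\OO'},\MM)\otimes\R$ whose integral points satisfy (iii). Only $\ell=2$ matters. Let $h_i$ be sections generating $\OO(H)$, and put $s^+=\sum_{i,j}f_jh_i^n$. At an ordering where $\alpha\neq0$, all terms of this sum have the prescribed sign. They generate $\MM$, and the real locus is compact. So for each section $s$, the ratio $s/s^+$ is bounded by an integer, uniformly at these orderings. Hence a small open cone $\Theta$ around $s^+$ will do.

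Let $\rho$ be the restriction to the horizontal components $C$ of $\tilde Z_{\OO'}$. These are spectra of rings of integers. Call $f$ admissible if $a$ is in the chosen class modulo $b$. By (\ref{res}), $\rho$ maps the admissible $f$ onto a product of cosets $s_C+b\mathfrak f\MM_C$, where $s_C$ generates the invertible module $\MM_C$ at the primes dividing $b\mathfrak f$.

Take a closed ball $\mathbf B\subset\Theta$. Its image $\rho(\mathbf B)$ contains a product of open boxes in the spaces $\MM_C\otimes\R$. By the prime number theorem of Hecke and Mitsui \cite{Mi}, for all large $t$, the dilation by $t$ of such a box contains an element of $s_C+b\mathfrak f\MM_C$ whose divisor is prime. The admissible $f$ with these restrictions form a translate of a fixed lattice of $\ker\rho$. So one of them lies within a distance of $t\mathbf B$ which is bounded independently of $t$. For $t$ large it belongs to $\Theta$.
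\end{proof}

\subsection{End of the proof of theorems \ref{lg} and \ref{onemodel}}

Take $f$ as in proposition \ref{choice}, and put $\eta=\xi-\alpha\cup f$. It suffices to show that $\eta=0$ over $K'$: the corestriction then gives $r\xi=\alpha\cup N_{K'/K}(f)$, and $r$ is prime to $n$. We now write $K,X,Y,\dots$ for their base changes to $\OO'$. The divisor of the function $f$ on $U\setminus E$ is $-nH$, so $\eta$ is defined on $U\setminus E$.

\subsubsection{The invariants along the strata}

Let $C$ be a one-dimensional stratum. We show that $\inv_{C,y}(\eta)=0$ for every closed point $y\in C$.
\begin{enumerate}
\item If $y$ is not a corner and $y\notin E$, this is lemma \ref{corner}.
\item If $y$ is a corner with image $x$, then $f=f_{j(x)}u$ with $u\equiv1$ modulo $\mathfrak m_x^M$. Since $f_{j(x)}$ generates $\mathcal J_x$, it is a solution at every valuation centered at $x$, by proposition \ref{glue}. Moreover $\inv_{C,y}(\alpha\cup u)=0$, by lemma \ref{corner} and the choice of $M$.
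\item Let $y\in E$. The valuation of rank $d-1$ attached to $C$ restricts to a valuation of $K$. Its residue field $\kappa_C$ is a global field, purely inseparable over the function field of $\pi(C)$. The iterated residue of $\eta$ is a class in $Br\,\kappa_C$, whose local invariants at the finite places are the $\inv_{C,y'}(\eta)$, $y'\in C$. It vanishes at the real places, by proposition \ref{choice}(iii). By proposition \ref{choice}(ii) and the two preceding cases, it vanishes at all finite places except possibly one. By reciprocity it vanishes there too.
\end{enumerate}
By proposition \ref{detect}, $\eta$ vanishes over the total ring of fractions of $K\otimes R$ for each $p\in\mathcal P$. In type (i) this says that $\eta=0$, which proves both theorems in that case.

\subsubsection{The remaining primes}

Let $K$ be of type (ii), and let $x\in X$ be a closed point of residue characteristic $p\notin\mathcal P$. We claim that $\eta$ vanishes over $F_x=\mathrm{Frac}\,\OO^h_{X,x}$. Put $U_x=U\times_X\Spec\OO^h_{X,x}$. By the choice of $\mathcal P$, and since $\kappa(x)$ is finite, $U_x$ has no cohomology in degrees $>d$ with coefficients in the twists of $\Z/\ell$.
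\begin{enumerate}
\item If $x\notin E$, then $\eta$ comes from $H^{d+1}(U_x,\Lambda(d))=0$.
\item Let $x\notin Z$. The class $\xi$ vanishes over $F_x$, for the same reason. The group $H^d(U_x,\Lambda(d-1))$ is divisible, so $\alpha=[L:K]\alpha'$ in it. At most $d-2$ components of $D$ pass through a point above $x$. By purity, $\pi^{-1}(U_x)$ has no cohomology in degree $d$, so $\pi^*\alpha'=0$. Therefore $\alpha=\cores\pi^*\alpha'=0$ over $F_x$.
\item Let $x\in Z\cap E$. The one-dimensional strata are \'etale over $Z$ above $x$, and $f$ has a simple zero on $Z$. So $D+E$ is a normal crossings divisor with $d$ components at each $y$ above $x$. By purity, the invariants identify $H^{d+1}(\pi^{-1}(U_x\setminus E),\Lambda(d))$ with $\bigoplus_y\Lambda$. As $\mathrm{cd}_\ell(U_x\setminus E)\leq d+1$ \cite[XV]{ILO}, the proof of lemma \ref{lift} shows that $\eta$ is the corestriction of an element of this group. The sum of its components is $\inv_{C,y}(\eta)=0$, and $G$ permutes the points $y$ transitively. Hence $\eta=0$ over $F_x$.
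\end{enumerate}

Thus $\eta$ vanishes at all flags of residue characteristic $p\notin\mathcal P$. By corollary \ref{flags}, it vanishes over the total ring of fractions of $K\otimes\Q_p$ for these primes as well. The same holds for $K\otimes\R$, since $\eta$ vanishes at all orderings. Finally, Jannsen's theorem \cite[Theorem 0.1]{Ja} says that $H^{d+1}(K,\Z/n(d))$ injects into the sum of the corresponding groups for the function fields over the completions of the field of constants. Hence $\eta=0$. \qed

\end{document}
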